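\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\eps{\varepsilon}
\def\F{\mathcal{F}}
\def\U{\mathbf{U}}
\def\V{\mathbf{V}}
\def\W{\mathbf{W}}
\newcommand{\pa}{\partial}
\newcommand{\mf}[1]{\mathbf{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diam}{diam}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\title[Entire solutions with prescribed asymptotics]{Entire solutions with prescribed asymptotics\\ for an elliptic system modelling phase separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the blow-down limits of the solutions with algebraic growth of
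\[
\Delta V_i=V_i\sum_{j\neq i}V_j^2,\qquad V_i>0\qquad\text{in $\R^N$},\quad i=1,\dots,k.
\]
Up to normalization, they are exactly the homogeneous harmonic maps into the tree with $k$ branches which have no trivial component. No symmetry or nondegeneracy is required. A map of degree $d$ is attained up to an error $O(|x|^\gamma)$ for every $\gamma>(d-1)/2$, and this threshold is sharp. For $k=2$, every nonconstant harmonic polynomial is attained, and every solution with algebraic growth is asymptotic to one. It also follows that the Liouville theorem of Soave and Terracini is sharp for all $N$ and $k$. The proofs combine a maximum principle for the distance between a solution and a harmonic map with a degree argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $N,k\ge2$. The system
\begin{equation}\label{system}
\Delta V_i=V_i\sum_{j\neq i}V_j^2,\qquad V_i>0\qquad\text{in $\R^N$},\quad i=1,\dots,k,
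\end{equation}
describes the transition layers between strongly competing condensates, see \cite{BLWZ,SZ17}. At large scales, a solution with algebraic growth resembles a homogeneous segregated configuration. This paper answers the inverse question: which configurations occur? To our knowledge, the most general result so far is that of Soave and Zilio \cite{SZ16}. Given a suitable group of isometries which permutes the components transitively, they construct an equivariant solution with the lowest growth rate compatible with the group. We remove both the symmetry and the minimality.

For $p\in\R^k$ we write $|p|:=\sum_i|p_i|$ and $\hat p_i:=p_i-\sum_{j\ne i}p_j$. The tree with $k$ branches is
\[
\Sigma:=\{p\in[0,+\infty)^k:\ p_ip_j=0\text{ for }i\ne j\}.
\]

\begin{definition}\label{def}
A continuous map $\W=(W_1,\dots,W_k)$ from an open subset of $\R^N$ into $\Sigma$ is \emph{harmonic} if every $W_i$ is subharmonic and every $\hat W_i$ is superharmonic. A \emph{symmetry} of a map $\W$ is a pair formed by $T\in\mathcal O(N)$ and a permutation $\pi$ such that $W_{\pi(i)}\circ T=W_i$ for all $i$.
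\end{definition}

The harmonic maps are the local minimizers of the Dirichlet energy among maps into $\Sigma$. For $k=2$ they are the pairs $(h^+,h^-)$ with $h$ harmonic.

\begin{theorem}\label{thm:main}
Let $\W:\R^N\to\Sigma$ be harmonic, and either homogeneous of degree $d>0$ or, more generally, such that
\[
r^{-d}\W(r\,\cdot)\to\W_\infty\quad\text{locally uniformly as $r\to+\infty$}.
\]
Assume that no component of $\W_\infty$ vanishes identically. Then \eqref{system} has a solution $\V$, having all the symmetries of $\W$, such that
\begin{equation}\label{rate}
|\V(x)-\W(x)|\le C_\gamma(1+|x|)^\gamma\quad\text{in $\R^N$, for every }\gamma>\frac{d-1}{2}.
\end{equation}
No solution satisfies $|\V-\W|=o(|x|^{(d-1)/2})$ as $|x|\to+\infty$.
\end{theorem}

The main theorem of \cite{SZ16} is the case in which $\W$ minimizes the degree in an equivariant class; see Section \ref{sec:app}, where further examples are given.

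A \emph{blow-down limit} of a solution $\V$ is a locally uniform limit of $\V(r_n\,\cdot)/H(r_n)^{1/2}$, where $r_n\to+\infty$ and $H(r):=r^{1-N}\int_{\pa B_r}\sum_iV_i^2$. Theorem \ref{thm:main} accounts for all of them.

\begin{theorem}\label{thm:char}
A map $\W$ is a blow-down limit of a solution of \eqref{system} with algebraic growth if and only if it is a homogeneous harmonic map into $\Sigma$, with no trivial component and with $\int_{\pa B_1}|\W|^2=1$.
\end{theorem}

The ``only if'' part is essentially known \cite{DWZ,ST}. For two components, the finer estimate \eqref{rate} also has a converse.

\begin{theorem}\label{thm:two}
Let $k=2$. For every harmonic polynomial $P$ of degree $d\ge1$ there is a solution of \eqref{system} satisfying \eqref{rate} with $\W=(P^+,P^-)$. Conversely, every solution with algebraic growth satisfies \eqref{rate} with $\W=(P^+,P^-)$ for some such $P$. In particular, its blow-down limit is unique.
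\end{theorem}

Let us place these results among the earlier ones. The one-dimensional solution was found in \cite{BLWZ}. Berestycki, Terracini, Wang and Wei \cite{BTWW} proved its uniqueness and constructed planar solutions with dihedral symmetry and algebraic growth. Solutions with exponential growth appear in \cite{SZ14}, and the first solutions depending on three or more variables in \cite{SZ16}. In the solutions of \cite{BTWW,SZ16} all the components are congruent. The blow-down analysis is due to \cite{BTWW} for $k=2$ and to \cite{ST} in general, and solutions with linear growth are one-dimensional by the work of Wang \cite{Wa1,Wa2}. In bounded domains, solutions of related two-component systems have been constructed near nondegenerate limits with smooth interfaces \cite{CS,KPV}. In our setting the interfaces are singular, and $\W_\infty$ may be degenerate.

Let $\mathcal L_k$ be the infimum of $\max_i\lambda_1(\omega_i)$ over the families of $k$ disjoint domains $\omega_i\subset\S^{N-1}$, where $\lambda_1$ is the first Dirichlet eigenvalue. Define $\ell_k>0$ by $\ell_k(\ell_k+N-2)=\mathcal L_k$. Soave and Terracini \cite[Theorem 1.1]{ST} proved that no solution of \eqref{system} has growth rate below $\ell_k$, and that the bound is attained if $N=2$ or $k\le3$.

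\begin{corollary}\label{cor}
For all $N,k\ge2$, the least growth rate of a solution of \eqref{system} is exactly $\ell_k$.
\end{corollary}

We do not decide whether \eqref{rate} can be achieved with $\gamma=(d-1)/2$. Nor do we prove uniqueness of $\V$, or uniqueness of blow-down limits when $k\ge3$.

The difficulty in Theorem \ref{thm:main} is the following. If we solve \eqref{system} in $B_R$ with boundary values $\W$, the interfaces produce errors of order $R^{(d-1)/2}$, and slowly growing modes of the linearized problem carry them to the origin. In \cite{BTWW,SZ16} the symmetry rules out the harmful modes. We cancel them instead, by adjusting finitely many parameters in the boundary values through a degree argument. Treating slow and fast modes separately is a classical device for minimal cones \cite{CHS}, and our linearization by compactness and comparison is in the spirit of \cite{DS}. The linearized operator is a version of the partition Laplacian, see \cite{BCCM,HHT}; a linearization at triple junctions appears in \cite{OV}. The main new tool is Proposition \ref{prop:max}, a maximum principle for the distance from a harmonic map. It holds for non-minimizing solutions, across the singular set, and almost down to the width of the transition layer.

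\medskip
\textbf{Structure of the paper:} Section \ref{sec:prel} contains preliminary material, examples and the proof of Corollary \ref{cor}. The maximum principle and the linearization are proved in Section \ref{sec:max}, and the three theorems in Section \ref{sec:constr}.

\section{Preliminaries and applications of Theorem \ref{thm:main}}\label{sec:prel}

If $\V$ solves \eqref{system}, then $\U=\V(r\,\cdot)/M$ solves
\begin{equation}\label{eps}
\Delta U_i=\eps^{-4}U_i\sum_{j\ne i}U_j^2,\qquad U_i>0,
\end{equation}
with $\eps=(rM)^{-1/2}$. By \cite{SZ15} and scaling, any solution of \eqref{eps} satisfies
\begin{equation}\label{lip}
\sup_{B_{r/2}(x)}|\nabla\U|\le \frac{C(N,k)}{r}\sup_{B_r(x)}|\U|.
\end{equation}
If $\V$ has algebraic growth, then $H(r)=r^{2d+o(1)}$ for some $d>0$, its \emph{growth rate}. Every sequence $r_n\to+\infty$ has a subsequence producing a blow-down limit, which is a $d$-homogeneous map into $\Sigma$ with no trivial component \cite[Theorem 1.4, Propositions 1.5 and 1.6]{ST}. If $k=2$, the limit is $(\Psi^+,\Psi^-)$ for a harmonic polynomial $\Psi$ \cite[Theorem 1.4]{BTWW}.

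We use the following facts on harmonic maps into $\Sigma$, see \cite{CL,CTV,GS,TT,WZ}. They coincide with the local energy minimizers, they satisfy \eqref{lip}, and they are preserved by locally uniform limits. The distance $|\W-\W'|$ between two of them is subharmonic. For $\W\not\equiv\mf0$, the frequency
\[
\frac{r\int_{B_r(x)}\sum_i|\nabla W_i|^2}{\int_{\pa B_r(x)}|\W|^2}=\frac r2\,\frac{d}{dr}\log\Big(r^{1-N}\int_{\pa B_r(x)}|\W|^2\Big)
\]
is well defined and non-decreasing in $r$, and it is constant only if $\W$ is homogeneous about $x$.

Let $\F_d$ be the class of entire harmonic maps $\W\not\equiv\mf0$ with $|\W|=O(|x|^d)$ at infinity. Their frequencies are at most $d$, so
\begin{equation}\label{doubling}
\sup_{B_R(x)}|\W|\le C(N,d)\,(R/r)^d\sup_{B_r(x)}|\W|\qquad\text{for }0<r<R.
\end{equation}
Hence $\F_d^1:=\{\W\in\F_d:\sup_{B_1}|\W|=1\}$ is compact under locally uniform convergence.

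For $a\ne b$ set $[h]_{ab}:=h^+e_a+h^-e_b$. We call a ball $B$ \emph{regular} for $\W$ if either $|\W|>0$ in $B$, or $\W=[h]_{ab}$ in $B$ with $h$ harmonic and $0<\sup_B|\nabla h|\le2\inf_B|\nabla h|$. Let $r_\W(x)$ be the supremum of the radii of the regular balls centred at $x$, or $0$ if there are none. The function $\min\{1,r_\W\}$ is $1$-Lipschitz, and $Z=Z(\W):=\{r_\W=0\}$ is the \emph{singular set}.

A point of $Z$ is either a critical zero of a nontrivial harmonic function, or has three nontrivial components in each neighbourhood. Points of the first kind lie in countably many submanifolds of codimension two. Those of the second kind form a set of locally finite $\mathcal H^{N-2}$ measure, by Alper's theorem \cite[Theorems 1.5 and 1.7]{Al} (add a variable if $N=2$). Thus
\begin{equation}\label{size}
\text{$Z$ has $\sigma$-finite $\mathcal H^{N-2}$ measure.}
\end{equation}
In particular $Z$ is polar, and $\{\W=\mf0\}$ has Lebesgue measure zero.

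The next lemma is a known clean-up property \cite{CKL,GS}. The one after it uses a covering argument in the style of \cite{HHL}.

\begin{lemma}\label{lem:stab}
Let $\W_n\to\W$ locally uniformly in $\F_d$, and $y\notin Z(\W)$. Then some ball centred at $y$ is regular for all $\W_n$ with $n$ large. If $\W(y)=\mf0$ and $\W=[h]_{ab}$ near $y$, then $\W_n=[h_n]_{ab}$ in this ball, and $h_n\to h$ smoothly.
\end{lemma}

\begin{proof}
We may assume that $\W(y)=\mf0$ and that $e:=\nabla h(y)$ is a unit vector. Put $z:=\sum_{j\ne a,b}W_{n,j}$. Suppose that $|\W_n-[h']_{ab}|\le\theta r$ in $B_r(x)$, where $h'$ is harmonic and $|\nabla h'-e|\le1/2$. Then $z$ is subharmonic, at most $\theta r$, and supported in $\{|h'|\le\theta r\}$, a set of measure at most $C\theta r^N$. Hence $z\le C\theta^2r$ in $\overline{B_{r/2}(x)}$.

Let $h''$ be the harmonic replacement of $W_{n,a}-W_{n,b}$ in $B_{r/2}(x)$. By subharmonicity of the distance, $|\W_n-[h'']_{ab}|\le C\theta^2r$ in that ball. Moreover $|\nabla h''-\nabla h'|\le C\theta$ in $B_{r/4}(x)$. If initially $\theta$ is small and $|\nabla h'-e|\le1/4$, this step can be repeated indefinitely, so $z(x)=0$. For $n$ large this applies to all $x$ in a fixed neighbourhood of $y$. There $h_n:=\hat W_{n,a}=-\hat W_{n,b}$ is harmonic and converges to $h$.
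\end{proof}

\begin{lemma}\label{lem:vol}
For $\alpha\in(0,1)$ there is $C=C(N,k,d,\alpha)$ such that
\[
|\{r_\W<t\}\cap B_\rho(x)|\le Ct^{2-\alpha}\rho^{N-2+\alpha}\qquad\text{for $\W\in\F_d$ and $0<t\le\rho$}.
\]
\end{lemma}

\begin{proof}
Given $\W_*\in\F_d^1$, by \eqref{size} we can cover $Z(\W_*)\cap\overline{B_1}$ with finitely many open balls of radii $\rho_i\le1/2$ such that $\sum\rho_i^{N-2+\alpha}\le1$. By Lemma \ref{lem:stab}, $r_\W$ is bounded away from zero on the rest of $\overline{B_1}$, uniformly for $\W$ near $\W_*$. By compactness there is $t_0>0$ such that, for every $\W\in\F_d$, the set $\{r_\W<t_0\}\cap B_1$ has a cover of this kind with all $\rho_i\ge t_0$.

Let $\nu(t):=\sup_{\W\in\F_d}t^{\alpha-2}|\{r_\W<t\}\cap B_1|$. Rescaling each ball, for $t\le t_0$ we get
\[
\nu(t)\le\sum_i\rho_i^{N-2+\alpha}\nu(t/\rho_i)\le\sup_{[2t,1]}\nu.
\]
So $\nu$ is bounded on $(0,1]$, and the lemma follows by scaling.
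\end{proof}

\subsection{The linearized operator}\label{sec:lin}
Let $\W\in\F_d$. A \emph{section} is a smooth function $\psi$ on $\{|\W|>0\}$ with the following property: near each zero of $\W$ outside $Z$, where $\W=[h]_{ab}$, the function $\sign(h)\psi$ extends smoothly. These are the sections of a flat line bundle over $\R^N\setminus Z$. Sections over open subsets are defined in the same way, and a section is \emph{harmonic} if its local representatives are.

Now let $\W$ be homogeneous, and write $\S=\S^{N-1}$. By \eqref{size}, $Z\cap\S$ is empty if $N=2$, and has $\sigma$-finite $\mathcal H^{N-3}$ measure otherwise. It thus has zero capacity in $\S$: there are $\chi_l\in C_c^\infty(\S\setminus Z)$ with $0\le\chi_l\le1$, $\chi_l\to1$ a.e.\ and $\int_\S|\nabla\chi_l|^2\to0$.

Let $Y$ be the $H^1$-completion of the sections with compact support in $\S\setminus Z$. It is dense in $L^2(\S)$. The embedding is compact, by the local Rellich theorem and the Sobolev inequality applied to $|\phi|$. Hence the Dirichlet form on $Y$ has eigensections $\phi_j$ forming an orthonormal basis of $L^2(\S)$. We write the eigenvalues as $\alpha_j(\alpha_j+N-2)$, with $0\le\alpha_j\to+\infty$.

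\begin{lemma}\label{lem:modes}
Let $\psi$ be a harmonic section over $B_R\setminus Z$, locally bounded in $B_R$. Then there are constants $c_j$ such that $\int_\S\psi(r\theta)\phi_j(\theta)\,d\theta=c_jr^{\alpha_j}$ for $0<r<R$.
\end{lemma}

\begin{proof}
For $\xi\in C_c^\infty(0,R)$ set
\[
\Psi(\theta):=\int\psi(r\theta)\xi(r)r^{N-3}dr,\qquad\Psi_1(\theta):=\int\psi(r\theta)(r^{N-1}\xi')'dr.
\]
These are bounded sections with $-\Delta_\theta\Psi=\Psi_1$ in $\S\setminus Z$. The identity
\[
\int_\S|\nabla(\chi_l\Psi)|^2=\int_\S\chi_l^2\Psi\Psi_1+\int_\S\Psi^2|\nabla\chi_l|^2
\]
shows that $\Psi\in Y$. Therefore $\int_\S\Psi_1\phi_j=\alpha_j(\alpha_j+N-2)\int_\S\Psi\phi_j$. This says that $c(r):=\int_\S\psi(r\theta)\phi_j$ solves $(r^{N-1}c')'=\alpha_j(\alpha_j+N-2)r^{N-3}c$. The solutions which are bounded near $0$ are the multiples of $r^{\alpha_j}$.
\end{proof}

\subsection{Examples}\label{sec:app}\

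\medskip\noindent\textbf{Equivariant solutions.} Take an admissible triplet in the sense of \cite{SZ16}, with optimal value $\ell$ and minimizer $\varphi$. The energy minimizer in $B_1$ with trace $\varphi$ is unique, hence equivariant. Comparison with $|x|^\ell\varphi(x/|x|)$ shows that its frequency at the origin is at most $\ell$. Its tangent maps at the origin are equivariant, so they have degree at least $\ell$. The frequency is therefore constant, and $|x|^\ell\varphi(x/|x|)$ is harmonic. Theorem \ref{thm:main} gives an equivariant solution for which $r^{-2\ell}H(r)$ has a positive finite limit. This is the main theorem of \cite{SZ16}.

\medskip\noindent\textbf{Components which are not congruent.} Let $P$ be a nonconstant homogeneous harmonic polynomial. Divide its nodal domains into $k$ nonempty classes, each containing domains of one sign only, and let $W_i=|P|$ on the $i$-th class and $W_i=0$ elsewhere. The inequalities of Definition \ref{def} hold off a polar set, hence everywhere, and Theorem \ref{thm:main} applies. For instance, $P=2x_3^2-x_1^2-x_2^2$ yields axially symmetric solutions in $\R^3$ with quadratic growth, both for $k=2$ and for $k=3$.

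\medskip\noindent\textbf{The plane.} In the same way, we may assign $k$ colours to the $n$ sectors of $r^{n/2}|\sin(n\theta/2)|$, provided that all colours are used and adjacent sectors differ. Together with \cite[Theorems 1.1 and 1.4]{ST}, this shows that for $N=2$ and $k\ge3$ the finite growth rates are exactly the numbers $n/2$ with $n\ge k$. The solutions of \cite{BTWW} require $k$ to divide $n$.

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorem 1.1]{ST} and Theorem \ref{thm:main}, it suffices to find a homogeneous harmonic map of degree at most $\ell_k$ with no trivial component. Such maps are expected from the theory of minimal partitions \cite{HHT}; we give a direct argument.

Let $D>\ell_k$. Choose disjoint domains $\omega_i\subset\S$ with $\lambda_1(\omega_i)\le D(D+N-2)$, and nonnegative first eigenfunctions $\varphi_i$. For $t$ in the standard simplex of $\R^k$, let $\W^t$ minimize the energy in $B_1$ with trace $(t_i\varphi_i)_i$. Comparison with the $D$-homogeneous extension shows that its frequency at the origin is at most $D$. By subharmonicity of the distance, $\W^t$ depends continuously on $t$. Also $W_i^t\equiv0$ if $t_i=0$.

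For $r<1$, the map $t\mapsto(\sup_{B_r}W_i^t)_i$, normalized to have sum one, sends each face of the simplex into itself. It is therefore onto, and for some $t$ the $k$ suprema are equal. Rescaling $B_r$ to $B_1$ and letting $r\to0$, $D\to\ell_k$, we obtain $\W\in\F_{\ell_k}$ with $\sup_{B_1}W_i=1$ for all $i$.

Let $q(r):=\sup_{B_r}W_i/\sup_{B_r}|\W|$. Since $\F^1_{\ell_k}$ is compact and nodal sets are null, $\{W_i>0\}$ fills a small fraction of $B_{2r}$ when $q(2r)$ is small. The mean value inequality and \eqref{doubling} then give $\theta\in(0,1)$ such that $q(2r)\le\theta$ implies $q(r)\le\theta$. As $q(1)=1$, we have $q(2^j)>\theta$ for all $j\ge0$. So a normalized limit of $\W(2^j\,\cdot)$ has no trivial component. It has constant frequency, at most $\ell_k$, and is the required map.
\end{proof}

\section{A maximum principle for the distance from a harmonic map}\label{sec:max}

Throughout this section $\eta\in(0,1/2)$ and $K\ge1$ are fixed, $\eps$ is small in terms of the fixed quantities, and
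\[
\tau:=\eps^{1-\eta}.
\]
Given a solution $\U$ of \eqref{eps} and an index $a$, the functions $u:=U_a$ and $v:=(\sum_{j\ne a}U_j^2)^{1/2}$ satisfy
\begin{equation}\label{pair}
\Delta u\le\eps^{-4}uv^2,\qquad\Delta v\ge\eps^{-4}u^2v,
\end{equation}
because $v\Delta v\ge\sum_{j\ne a}U_j\Delta U_j$. We say that $\U$ is \emph{separated} at a point if, for each $a$, the inequality $u\ge\tau$ implies $v\le\eps^{10}$ there.

\begin{proposition}\label{prop:max}
Let $\Omega$ be bounded and open, $\eps_n\to0$ and $\eps_n^{1-2\eta}\le\delta_n\le K$. Let $\W_n\in\F_d$ with $\sup_{B_1}|\W_n|\le K$. Let $\U_n\in C(\overline\Omega)$ solve \eqref{eps} in $\Omega$ with $\eps=\eps_n$, and be separated in $\overline\Omega$. Assume that
\[
f_n:=|\U_n-\W_n|/\delta_n\le K.
\]
Let $\varphi\ge0$ be smooth and superharmonic near $\overline\Omega$. If $f_n\le\varphi+o(1)$ uniformly on $\pa\Omega$, then $f_n\le\varphi+o(1)$ uniformly in $\Omega$.
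\end{proposition}

The proof needs four lemmas. In the first we slide barriers built on the one-dimensional solution, using that \eqref{pair} is cooperative in $(u,-v)$.

By \cite{BLWZ} there is a positive increasing function $\Theta$ with linear growth such that $\Theta''(t)=\Theta(t)\Theta(-t)^2$. After scaling, $\Theta'(+\infty)=1$. Since $\Theta''\ge\Theta(0)^2\Theta$ for $t\le0$, the functions $\Theta$ and $\Theta'$ decay exponentially at $-\infty$, and $\Theta'\ge\Theta(0)\Theta$ for $t\le0$. It follows that
\begin{equation}\label{profile}
\Theta''\le Ce^{-c|t|},\qquad|\Theta-t^+|+|\Theta-t\Theta'|\le C,\qquad\Theta'\ge c\min\{1,\Theta\}.
\end{equation}

\begin{lemma}\label{lem:barrier}
There is $C_0=C_0(N,K)$ with the following property. Let $\Omega$ be open with $\diam\Omega\le K\rho$, where $\rho\le1$. Let $u,v\in C^2(\Omega)\cap C(\overline\Omega)$ satisfy \eqref{pair} and $0\le u,v\le K$. Let $h\in C^3(\overline\Omega)$ be subharmonic, with
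\begin{equation}\label{nondeg}
\begin{gathered}
|\nabla h|\ge L/K,\qquad\rho^{-1}\osc h+|\nabla h|+\rho|D^2h|+\rho^2|D^3h|\le KL,\\
C_0\tau/\rho\le L\le\log^2\eps.
\end{gathered}
\end{equation}
Let $\sigma\in[\eps^{20},\eps^{10}]$. If $u\ge h^+$ and $v\le h^-+\sigma$ on $\pa\Omega$, then
\[
u\ge(h-C_0\tau)^+,\qquad v\le(h-C_0\tau)^-+2\sigma\qquad\text{in }\Omega.
\]
\end{lemma}

\begin{proof}
Put $\kappa:=\tau/(L\rho)\le1/C_0$ and $\eps':=\eps|\log\eps|$. Note that $L\ge\tau$ and $\rho\ge\eps$. Fix $x_0\in\Omega$ and add $\tau\rho^{-2}(|x-x_0|^2-K^2\rho^2)$ to $h$. This lowers $h$ by at most $K^2\tau$ and, for $C_0$ large, preserves the bounds on $h$ up to a fixed factor. So we may assume $\Delta h\ge\tau\rho^{-2}$.

\smallskip\noindent\textbf{The barriers.} For $s\in\R$ set
\[
p:=h-s,\qquad\lambda:=\eps|\nabla h|^{1/2},\qquad t:=p/\lambda,\qquad A_\pm:=\lambda\Theta(\pm t).
\]
Then $\lambda\ge\eps^2$ and $\lambda+\rho|\nabla\lambda|+\rho^2|\Delta\lambda|\le C\eps'$. A direct computation gives
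\[
\Delta A_+=\Theta'\Delta h+(\Theta-t\Theta')\Delta\lambda+\lambda^{-1}\Theta''|\nabla h-t\nabla\lambda|^2,
\]
and $\lambda^{-1}\Theta''|\nabla h|^2=\eps^{-4}A_+A_-^2$ by the choice of $\lambda$.

Let $T:=\eps^{-\eta/2}$, so that $T\eps'=o(\tau)$. For $|t|\le T$ we have $|t\nabla\lambda|=o(\kappa)|\nabla h|$. For $t\ge-T$ we have $|(\Theta-t\Theta')\Delta\lambda|\le CT\eps'\rho^{-2}\Theta'\le\frac12\Theta'\Delta h$. Outside these ranges, the terms containing $\Theta''$, respectively $\Theta-t\Theta'$, are smaller than any power of $\eps$. Arguing in the same way for $A_-$, we obtain
\begin{equation}\label{ineq}
\begin{aligned}
\Delta A_+&\ge(1-\kappa)\eps^{-4}A_+A_-^2+\tfrac\tau2\Theta'(t)-\eps^{100},\\
\Delta A_-&\le(1+\kappa)\eps^{-4}A_+^2A_--\tfrac\tau2\Theta'(-t)+\eps^{100}.
\end{aligned}
\end{equation}
Define $\underline u:=(1+\kappa)A_+-\sigma$ and $\overline v:=(1-\kappa)A_-+\sigma$. For large $s$ we have $u>\underline u$ and $v<\overline v$ in $\overline\Omega$, and this fails for very negative $s$. Hence for some $s$ both weak inequalities hold in $\overline\Omega$, and one of them is an equality at a point $x_1$.

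\smallskip\noindent\textbf{The contact point is not interior.} Suppose that $x_1\in\Omega$ and $u=\underline u$ there. At $x_1$ we have $\sigma/2\le A_+\le K+1$, so $\Theta'(t)\ge cA_+$ by \eqref{profile}. Moreover
\[
(1+\kappa)\Delta A_+\le\Delta u\le\eps^{-4}(1+\kappa)A_+\big((1-\kappa)^2A_-^2+2K\sigma\big).
\]
With \eqref{ineq} this gives $c\tau A_+\le C\eps^6A_++\eps^{100}$, contradicting $A_+\ge\eps^{20}/2$.

Suppose instead that $v=\overline v$ at $x_1\in\Omega$. There $A_-\le2K$, so $\Theta'(-t)\ge cA_-$. Also $(1+\kappa)^2A_+^2\le u^2+C\sigma$. Hence
\[
\eps^{-4}u^2v\le(1-\kappa)\Delta A_-\le\eps^{-4}(v-\sigma)(u^2+C\sigma)-c\tau A_-+\eps^{100}.
\]
It follows that $\eps^{16}u^2+c\tau A_-\le C\eps^6A_-+\eps^{100}$. This is impossible, because $u\ge A_+-\sigma$ and $\max\{A_+,A_-\}\ge\Theta(0)\eps^2$.

\smallskip\noindent\textbf{Conclusion.} Thus $x_1\in\pa\Omega$. Let $\Phi:=p+\kappa|p|$. By \eqref{profile}, $\underline u=\Phi^++O(\eps')$ and $\overline v=\Phi^-+O(\eps')$. Moreover $A_\pm\le\eps^{100}$ where $\pm p\le-\tau$.

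If $u=\underline u$ at $x_1$, then $p>-\tau$ and $h\le u\le\Phi+2\tau$ at $x_1$. If $v=\overline v$ at $x_1$, then $h^-\ge(1-\kappa)A_->0$, and so $h\le\Phi+\tau$ at $x_1$. Since $\osc(\Phi-h)\le\kappa\osc h\le C\tau$, in both cases $\Phi\ge h-C\tau$ throughout $\Omega$. The lemma follows from $u\ge\underline u$ and $v\le\overline v$, as $\overline v\le2\sigma$ where $\Phi\ge2\tau$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $\U$ solve \eqref{eps} with $|\U|\le K$.
\begin{itemize}
\item[($i$)] If $\U$ is defined in $B_{1/K}(x)$, it is separated at $x$.
\item[($ii$)] If $\U\in C(\overline{B_1})$ is a solution in $B_1$ whose trace $\mf g$ is a $K$-Lipschitz map into $\Sigma$, it is separated in $\overline{B_1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U_a(x)\ge\tau$. Suppose that $|\nabla\U|\le C|\log\eps|$ in $B_r(x)$, with $r=c\tau/|\log\eps|$ and $c$ small. Then $\Delta v\ge\frac14\eps^{-4}\tau^2v$ in this ball, so
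\begin{equation}\label{decay}
v(x)\le C\exp(-c\eps^{-2}\tau r)\le\eps^{10}.
\end{equation}
Together with \eqref{lip}, this proves ($i$).

For ($ii$), let $x\in B_1$ and let $x^*$ be a nearest boundary point. Put $\rho:=\max\{1-|x|,\eps^{1-\eta/2}\}$ and $\Lambda:=C_1|\log\eps|$, with $C_1$ large. Each $U_i$ lies below the Poisson integral of $g_i$, whence
\[
U_i\le g_i(x^*)+C\rho|\log\eps|\qquad\text{in }B_1\cap B_{5\rho}(x^*).
\]
If $|\mf g(x^*)|\le\Lambda\rho$, then $U_a(x)\ge\tau$ forces $\rho\ge c\tau/|\log\eps|$, so $\rho=1-|x|$. By \eqref{lip} we have $|\nabla\U|\le C|\log\eps|$ in $B_{\rho/2}(x)$, and \eqref{decay} applies.

Otherwise $g_b(x^*)>\Lambda\rho$ for some $b$. Consider the pair $(u,v)$ associated with $b$, and set
\[
y^*:=(1+\rho)x^*,\quad\Omega:=B_1\cap B_{4\rho}(y^*),\quad h(y):=\frac{\Lambda\rho}{2}\Big(\frac{\rho^N}{|y-y^*|^N}-3^{-N}\Big).
\]
On $\pa\Omega\cap\pa B_1$ we have $u\ge\Lambda\rho/2\ge h^+$ and $v=0$. On the rest of $\pa\Omega$ we have $h^+=0$ and $v\le C\rho|\log\eps|\le h^-$. Also $h(x)\ge c\Lambda\rho$. Lemma \ref{lem:barrier}, with $\eta/2$ in place of $\eta$, $L=\Lambda$ and $\sigma=\eps^{20}$, gives $v(x)\le2\eps^{20}$. Hence $a=b$, and $\U$ is separated at $x$.
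\end{proof}

Next we show that $u-v$ is almost superharmonic. To handle critical points of the test function we take suprema over balls, as in \cite{Ca}.

\begin{lemma}\label{lem:comp}
Let $\U\in C(\overline\Omega)$ solve \eqref{eps} in $\Omega$ and be separated in $\overline\Omega$, with $|\U|\le K$. Suppose that $\Omega\subset B_\rho(x_0)$, $\rho\le1$, and that $h$ is subharmonic. Set
\[
E:=\min_{\pa\Omega}(u-v-h)-\min_{\overline\Omega}(u-v-h).
\]
\begin{itemize}
\item[($i$)] If $h$ satisfies the assumptions of Lemma \ref{lem:barrier}, then $E\le C\tau$.
\item[($ii$)] If $\Delta h\ge0$ and $\rho^l|D^lh|\le Km$ in $B_{2\rho}(x_0)$ for $l=1,2,3$, where $C\tau\le m\le K\rho$, then $E\le Cm^{4/5}\tau^{1/5}$.
\end{itemize}
\end{lemma}

\begin{proof}
($i$) After adding a constant to $h$, the minimum on $\pa\Omega$ is zero. By separation, $u\ge(h-\tau)^+$ and $v\le(h-\tau)^-+\eps^{10}$ on $\pa\Omega$. Now apply Lemma \ref{lem:barrier} to $h-\tau$.

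($ii$) Suppose that $E\ge\omega m$, where $\omega:=(C_1\tau/m)^{1/5}\le1$ and $C_1$ is large. With $r:=c\omega\rho$ and $c$ small, set
\[
h_1(x):=h(x)+\frac{\omega m}{4\rho^2}|x-x_0|^2,\qquad\tilde h(x):=\max_{|\xi|\le r}h_1(x+\xi).
\]
Then $0\le\tilde h-h\le\omega m/2$ in $\overline\Omega$. So $u-v-\tilde h$ attains its minimum $\mu$ at some $x_1\in\Omega$, and is at least $\mu+\omega m/2$ on $\pa\Omega$.

The function $\xi\mapsto h_1(x_1+\xi)-\frac{\omega m}{4\rho^2}|\xi|^2$ is subharmonic, so it attains its maximum over $\overline{B_r}$ at a point $\xi$ with $|\xi|=r$. For this $\xi$ we have $\tilde h(x_1)=h_1(x_1+\xi)$. The radial derivative there is nonnegative, whence
\[
L:=|\nabla h_1(x_1+\xi)|\ge c\omega^2m/\rho.
\]
The function $h_2(x):=h_1(x+\xi)-\frac{\omega m}{4\rho^2}|x-x_1|^2$ is subharmonic. In $B_{\rho'}(x_1)$, with $\rho':=c'\omega^2\rho$ and $c'$ small, it satisfies \eqref{nondeg} with $\rho'$ in place of $\rho$ and a constant independent of $C_1$. Indeed $\rho'|D^2h_2|\le L/2$ and $L\rho'\ge c\omega^4m\ge cC_1\tau$. Finally, $u-v-h_2$ equals $\mu$ at $x_1$, and is at least $\mu+c\omega^5m$ on $\pa(\Omega\cap B_{\rho'}(x_1))$. Part ($i$) gives $c\omega^5m\le C\tau$, which is false for $C_1$ large.
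\end{proof}

These local errors will be absorbed by a weight adapted to the singular set.

\begin{lemma}\label{lem:weight}
Let $\W\in\F_d$, let $\Omega$ be bounded, and let $\alpha\in(0,1)$. There is a smooth function $\zeta$ on the $2$-neighbourhood of $\Omega$, with $0\le\zeta\le C\eps^{-\alpha}$ and $-\Delta\zeta\ge1/4$, such that the following holds. If $x_0\in\Omega$ and $r:=\min\{1,r_\W(x_0)\}\ge\eps$, then
\[
-\Delta\zeta\ge r^{-2}/16,\qquad r^l|D^l\zeta|\le C\eps^{-\alpha}\quad(l\le3)\qquad\text{in }B_{r/8}(x_0).
\]
The constant $C$ does not depend on $\W$ or $\eps$.
\end{lemma}

\begin{proof}
For dyadic $t\in[\eps,4]$, let $\chi_t$ be the mollification, with radius $t/4$, of the characteristic function of $\{\min\{1,r_\W\}<t\}$. Let $-\Delta\zeta=\sum_tt^{-2}\chi_t$ in a large fixed ball, with zero boundary values. The Green function is at most $C|x-y|^{2-N-\alpha/2}$. Splitting into dyadic annuli about $x$ and using Lemma \ref{lem:vol}, we see that the term of index $t$ contributes at most $Ct^{-\alpha}$ to $\zeta(x)$. Thus $\zeta\le C\eps^{-\alpha}$. Also $\chi_2\equiv1$.

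In $B_{r/4}(x_0)$ we have $\chi_t=0$ for $t\le r/2$ and $\chi_t=1$ for $t\ge2r$. This gives the lower bound on $-\Delta\zeta$, and also $|D^l\Delta\zeta|\le C_lr^{-2-l}$. Interior estimates complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
Suppose that $\max_{\overline\Omega}(f_n-\varphi)\ge3c_0>0$ along a subsequence. We drop the index $n$; constants may depend on $c_0$ and $\varphi$. Let $\kappa:=\eps^{\eta/20}$ and take $\zeta$ from Lemma \ref{lem:weight} with $\alpha=\eta/40$. Then $\kappa\zeta\to0$ uniformly, and $\tau\le\eps^\eta\delta$.

For $p,q\in\Sigma$ one has $|p-q|=\max_i(\hat p_i-\hat q_i)$. By separation, $\U$ is within $C\tau$ of $\Sigma$, so
\[
F:=\max_i(\hat U_i-\hat W_i)=|\U-\W|+O(\tau).
\]
Hence the maximum $M$ of $F-\delta(\varphi+\kappa\zeta)$ is at least $2c_0\delta$. On $\pa\Omega$ this function is at most $M-c_0\delta$. Let $x_0\in\Omega$ be a maximum point.

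Suppose first that some component of $\U(x_0)$ exceeds $\tau$. By separation, $|\Delta U_j|\le C\eps^6$ near $x_0$ for every $j$. Each function $\hat U_i-\hat W_i-\delta(\varphi+\kappa\zeta)$ then has Laplacian at least $\delta\kappa/4-C\eps^6>0$ near $x_0$. But one of them has a maximum at $x_0$, a contradiction.

Therefore $|\U(x_0)|\le k\tau$, and $|\W(x_0)|=F(x_0)+O(\tau)\in[c_0\delta,C\delta]$. Let $a$ be the index with $W_a(x_0)>0$, and let $(u,v)$ be the corresponding pair. Since $\W$ is uniformly Lipschitz on bounded sets, $r:=\min\{1,r_\W(x_0)\}\ge c\delta\ge\eps$. The ball $B_{r/2}(x_0)$ is regular, so in it $\hat W_a$ is harmonic and $|\hat W_a|=|\W|$.

Let $\rho:=c_1r$, where $c_1\le1/16$ is so small that $\varphi$ is superharmonic in $B_{2\rho}(x_0)$. For $c_2$ small,
\[
h:=\hat W_a-\delta(\varphi+\kappa\zeta)-M-c_2\delta\kappa\rho^{-2}|x-x_0|^2
\]
is subharmonic in $B_{2\rho}(x_0)$. By separation, $u-v=\hat U_a+O(\tau)\ge\hat W_a-F-C\tau$ in $\overline\Omega$. Consequently
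\[
u-v-h\ge c_2\delta\kappa-C\tau\qquad\text{on }\pa(\Omega\cap B_\rho(x_0)),
\]
while $u-v-h=O(\tau)$ at $x_0$. In the notation of Lemma \ref{lem:comp}, applied in $\Omega\cap B_\rho(x_0)$, we have
\begin{equation}\label{deficit}
E\ge c\,\delta\eps^{\eta/20}.
\end{equation}

Put $m:=\delta+\sup_{B_{r/4}(x_0)}|\W|\le C\rho$. For $l=1,2,3$ we have $\rho^l|D^l\hat W_a|\le Cm$ and $\rho^l|D^l(h-\hat W_a)|\le C\delta$ in $B_{2\rho}(x_0)$. If $m\le\delta\eps^{-\eta/10}$, Lemma \ref{lem:comp}($ii$) gives $E\le C\delta\eps^{3\eta/25}$, contradicting \eqref{deficit}.

If $m>\delta\eps^{-\eta/10}$, the Harnack inequality shows that $\W$ vanishes somewhere in $B_{r/2}(x_0)$. By the definition of a regular ball, $|\nabla\hat W_a|\ge cm/\rho$ there. As $\delta=o(m)$, the function $h$ satisfies \eqref{nondeg} with $L=m/\rho$. Lemma \ref{lem:comp}($i$) gives $E\le C\tau\le C\delta\eps^\eta$, again contradicting \eqref{deficit}.
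\end{proof}

We can now linearize.

\begin{proposition}\label{prop:lin}
Let $\delta_n\to0$ and $\delta_n\ge\eps_n^{1-2\eta}$, and let $\W_n\to\W_*$ locally uniformly in $\F_d$. Let $\U_n$ solve \eqref{eps} with $\eps=\eps_n$ in sets exhausting an open set $D$. Assume that $f_n:=|\U_n-\W_n|/\delta_n$ is locally uniformly bounded in $D$. Then, along a subsequence,
\[
\psi_n:=(|\U_n|-|\W_n|)/\delta_n\to\psi\quad\text{locally uniformly in }D\cap\{|\W_*|>0\},
\]
where $\psi$ is a harmonic section for $\W_*$ over $D\setminus Z(\W_*)$, locally bounded in $D$. If $\psi\equiv0$, then $f_n\to0$ locally uniformly in $D$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sep}($i$), $\U_n$ is separated on compact subsets of $D$. On compact subsets of $\{|\W_*|>0\}$ we therefore have $|\Delta\psi_n|\le C\eps_n^6/\delta_n\to0$ and $f_n=|\psi_n|+o(1)$. Since $|\psi_n|\le f_n$, a subsequence converges there to a harmonic function $\psi$.

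Near a zero of $\W_*$ outside $Z(\W_*)$, Lemma \ref{lem:stab} gives $\W_n=[h_n]_{ab}$, with $h_n\to h$ smoothly and $\nabla h\ne0$. The subharmonic function $\sum_{j\ne a,b}U_{n,j}$ is $O(\delta_n)$. It is $O(\eps_n^{10})$ outside $\{|h_n|\le C\delta_n\}$, a set of measure $O(\delta_n)$. So it is $o(\delta_n)$ in a smaller ball.

Let $q_n:=(U_{n,a}-U_{n,b}-h_n)/\delta_n$. These functions are bounded, and converge to $\sign(h)\psi$ locally uniformly in $\{h\ne0\}$. For smooth subharmonic $\varphi$, apply Lemma \ref{lem:comp}($i$) to the index $a$ and the function $h_n+\delta_n\varphi$. On every small ball $B$ we get
\[
\min_{\overline B}(q_n-\varphi)\ge\min_{\pa B}(q_n-\varphi)-o(1).
\]
Thus $\underline q(x):=\liminf_{n\to\infty,\,y\to x}q_n(y)$ is superharmonic in the viscosity sense, hence superharmonic. Exchanging $a$ and $b$, the corresponding upper limit $\overline q$ is subharmonic. Now $\overline q-\underline q\ge0$ is subharmonic and vanishes a.e., so it vanishes identically. Hence $\sign(h)\psi$ has a harmonic extension.

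Finally, $\overline f(x):=\limsup_{n\to\infty,\,y\to x}f_n(y)$ is subharmonic in $D$. Indeed, suppose that a smooth $\varphi$ with $\Delta\varphi(x)<0$ touches $\overline f$ strictly from above at $x$. Then $\varphi(x)>0$, since otherwise $x$ would be a minimum point of $\varphi$. Proposition \ref{prop:max}, applied on a small ball to $\varphi$ minus a small constant, gives a contradiction. If $\psi\equiv0$, then $\overline f=0$ a.e., and so $\overline f\equiv0$.
\end{proof}

\section{Construction of solutions with prescribed asymptotics}\label{sec:constr}

Let $\W$ be as in Theorem \ref{thm:main}, and put $\W^r:=r^{-d}\W(r\,\cdot)\in\F_d$. The limit $\W_\infty$ is a $d$-homogeneous harmonic map. It is locally Lipschitz, so $d\ge1$. We call a map \emph{symmetric} if it has all the symmetries $(T,\pi)$ of $\W$, and a function \emph{invariant} if it is unchanged by all these $T$. The proof has three steps: an a priori estimate in large balls, a degree argument, and an improvement of the exponent.

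Let $\phi_j$ and $\alpha_j$ be associated with $\W_\infty$ as in Section \ref{sec:lin}. The symmetries commute with the linearized operator. So we may assume that each $\phi_j$ is either invariant or orthogonal to all invariant functions. Fix
\[
\frac{d-1}{2}<\gamma<\gamma'<d\quad\text{such that no $\alpha_j$ lies in }\Big(\frac{d-1}2,\gamma'\Big].
\]
Relabel so that $\phi_1,\dots,\phi_J$ are the invariant eigensections with $\alpha_j<\gamma$; possibly $J=0$. Define $\eta$ by $1-2\eta=2(d-\gamma)/(d+1)\in(0,1)$. The rescaling $r^{-d}\V(r\,\cdot)$ leads to \eqref{eps} with $\eps=r^{-(d+1)/2}$, and then $r^{\gamma-d}=\eps^{1-2\eta}$.

Multiply $\phi_1,\dots,\phi_J$ by a cut-off function of $|\W_\infty|$ which is close to $1$ in measure, and take linear combinations. We obtain invariant functions $\tilde\phi_j\in C_c^\infty(\S\cap\{|\W_\infty|>0\})$ with $\int_\S\tilde\phi_j\phi_l=\delta_{jl}$ for $j,l\le J$. For $y\in\R^J$ define $\mf g=\mf g_{R,y}$ on $\S$ by
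\[
g_i:=W_i^R+\mf 1_{\{W_{\infty,i}>0\}}\sum_{j=1}^Jy_j\tilde\phi_j.
\]
There is $y_0>0$ such that, for $|y|\le y_0$ and $R$ large, these are symmetric, uniformly Lipschitz maps into $\Sigma$ with no trivial component. We consider the problem
\begin{equation}\label{dir}
\text{$\U$ solves \eqref{eps} in $B_1$ with $\eps=R^{-(d+1)/2}$},\qquad\U=\mf g_{R,y}\text{ on }\pa B_1.
\end{equation}
Its solutions are uniformly bounded, by subharmonicity, and separated in $\overline{B_1}$, by Lemma \ref{lem:sep}($ii$). For $R\ge r_0$ set
\begin{align*}
\omega_R(x)&:=R^{\gamma-d}\max\{r_0/R,|x|\}^\gamma,\\
\Pi_R(\U)&:=\Big(\int_\S\sum_i(U_i-W_i^R)\Big(\frac{r_0\theta}{R}\Big)\,\phi_j(\theta)\,d\theta\Big)_{j=1,\dots,J}.
\end{align*}

\begin{lemma}\label{lem:apriori}
If $r_0$ is large enough, the following holds for all $R\ge r_0$, all $|y|\le y_0$, and every symmetric solution $\U$ of \eqref{dir}.
\begin{itemize}
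\item[($i$)] If $\Pi_R(\U)=0$ and $|\U-\W^R|\le\omega_R$ in $\overline{B_1}$, then $|y|<y_0$ and $|\U-\W^R|<\omega_R$ in $\overline{B_1}$.
\item[($ii$)] If $R=r_0$ and $y=0$, then $|\U-\W^R|<\omega_R$ in $\overline{B_1}$.
\end{itemize}
\end{lemma}

\begin{proof}
($i$) The bound on $\pa B_1$ gives $|y|\le CR^{\gamma-d}<y_0$. Suppose that the other assertion fails for sequences $R_n\ge r_{0,n}\to+\infty$, $y_n$ and $\U_n$. Then $\V_n:=R_n^d\U_n(\cdot/R_n)$ satisfies
\[
|\V_n-\W|\le\max\{r_{0,n},|x|\}^\gamma\qquad\text{in }\overline{B_{R_n}},
\]
with equality at some point $x_n$. Let $r_n:=\max\{r_{0,n},|x_n|\}$. We pass to subsequences freely.

\smallskip\noindent\textbf{Case 1: $R_n/r_n\to+\infty$.} Apply Proposition \ref{prop:lin} in $\R^N$ to $r_n^{-d}\V_n(r_n\,\cdot)$ and $\W^{r_n}$, with $\delta_n=r_n^{\gamma-d}$. Here $\max_{\overline{B_1}}f_n=1$. The limit $\psi$ is invariant and satisfies $|\psi|\le\max\{\varrho,|x|\}^\gamma$, where $\varrho:=\lim r_{0,n}/r_n\in[0,1]$.

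Let $c_j$ be the constants of Lemma \ref{lem:modes}. Letting $r\to+\infty$ shows that $c_j=0$ if $\alpha_j>\gamma$. By invariance, it remains to consider $j\le J$. If $\varrho=0$, we get $c_j=0$ by letting $r\to0$. If $\varrho>0$, the condition $\Pi_{R_n}(\U_n)=0$ and dominated convergence give $c_j\varrho^{\alpha_j}=0$. Hence $\psi\equiv0$ and $f_n\to0$ locally uniformly, a contradiction.

\smallskip\noindent\textbf{Case 2: $R_n/r_n$ is bounded.} Apply Proposition \ref{prop:lin} in $B_1$ to $\U_n$ and $\W^{R_n}$, with $\delta_n=R_n^{\gamma-d}$. Now $c\le\max_{\overline{B_1}}f_n\le1$, and $y_n/\delta_n\to b\in\R^J$. Near a boundary point where $|\W_\infty|>0$, separation gives $\Delta\psi_n\to0$ uniformly, and the boundary values of $\psi_n$ converge smoothly. So $\psi_n\to\psi$ locally uniformly in $\overline{B_1}\cap\{|\W_\infty|>0\}$, and $\psi=\sum b_j\tilde\phi_j$ on the boundary.

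Letting $r\to1$ in Lemma \ref{lem:modes}, we find $c_j=b_j$ for $j\le J$. As in Case 1, now with $\varrho:=\lim r_{0,n}/R_n\in[0,1]$, these coefficients vanish. Thus $b=0$, and $f_n\to0$ uniformly on $\pa B_1$. Proposition \ref{prop:max} with $\varphi=0$ gives $f_n\to0$ uniformly in $B_1$, a contradiction.

\smallskip
($ii$) Otherwise there are solutions with $R_n\to+\infty$, $y_n=0$ and $\delta_n:=\max|\U_n-\W^{R_n}|\ge R_n^{\gamma-d}$. The sequence $\delta_n$ is bounded. Then $f_n=0$ on $\pa B_1$ and $\max f_n=1$, contradicting Proposition \ref{prop:max}.
\end{proof}

\begin{lemma}\label{lem:degree}
There is a symmetric solution $\V$ of \eqref{system} such that $|\V-\W|\le\max\{r_0,|x|\}^\gamma$ in $\R^N$.
\end{lemma}

\begin{proof}
Let $X$ be the Banach space of symmetric maps in $C(\overline{B_1};\R^k)$. For $R\ge r_0$, $\U\in X$ and $|y|\le y_0$, let $\tilde\U\in X$ solve the linear problems
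\[
\Delta\tilde U_i=R^{2d+2}\tilde U_i\sum_{j\ne i}U_j^2\ \text{ in }B_1,\qquad\tilde\U=\mf g_{R,y}\ \text{ on }\pa B_1.
\]
By the maximum principle, $\tilde\U$ is uniformly bounded and has positive components in $B_1$. The map
\[
\mathcal T_R(\U,y):=\big(\tilde\U,\ y-\Pi_R(\tilde\U)\big)
\]
is continuous in $(R,\U,y)$ and compact on bounded sets. Its fixed points are the symmetric solutions of \eqref{dir} with $\Pi_R(\U)=0$. Let
\[
\mathcal O_R:=\{(\U,y)\in X\times\R^J:\ |\U-\W^R|<\omega_R\text{ in }\overline{B_1},\ |y|<y_0\}.
\]
The union of the sets $\{R\}\times\mathcal O_R$ is relatively open in $[r_0,+\infty)\times X\times\R^J$. By Lemma \ref{lem:apriori}($i$), its relative boundary contains no fixed point. So the Leray--Schauder degree $\deg(I-\mathcal T_R,\mathcal O_R,0)$ does not depend on $R$.

For $R=r_0$ we have $\Pi_R(\tilde\U)=y$, so $\mathcal T_R$ takes values in $X\times\{0\}$. By the reduction property, the degree equals that of $\U\mapsto\U-\tilde\U$ on the slice $\mathcal O_{r_0}\cap\{y=0\}$. By Lemma \ref{lem:apriori}($ii$), this slice contains all the zeros of that map in $X$. Since $\U\mapsto\tilde\U$ has bounded range, the degree is $1$.

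Thus $\mathcal T_R$ has a fixed point in $\mathcal O_R$ for every $R\ge r_0$. Scaling back, we obtain symmetric solutions in $B_R$ which satisfy the stated bound. By elliptic estimates, a subsequence converges to a nonnegative entire solution as $R\to+\infty$. No component of the limit is trivial, because $\gamma<d$. All of them are therefore positive, by the strong maximum principle.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:main}]
Let $\V$ be given by Lemma \ref{lem:degree}, and put $F(r):=\sup_{B_r}|\V-\W|$. Suppose that $r^{-\gamma_1}F(r)$ is unbounded on $[1,+\infty)$ for some $\gamma_1\in((d-1)/2,\gamma)$. Since $F(r)=O(r^\gamma)$, the function $F(r)/(r^{\gamma_1}+r^{\gamma'}/n)$ attains its maximum over $[1,+\infty)$ at some $r_n$. These maxima diverge. Hence $r_n\to+\infty$, $F(r_n)\ge r_n^{\gamma_1}$ for $n$ large, and
\[
F(tr_n)\le\max\{t^{\gamma_1},t^{\gamma'}\}F(r_n)\qquad\text{for }t\ge1/r_n.
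\]
Apply Proposition \ref{prop:lin} to $r_n^{-d}\V(r_n\,\cdot)$ and $\W^{r_n}$, with $\delta_n=r_n^{-d}F(r_n)$ and the value of $\eta$ corresponding to $\gamma_1$. The limit satisfies $|\psi|\le\max\{|x|^{\gamma_1},|x|^{\gamma'}\}$. No $\alpha_j$ lies in $[\gamma_1,\gamma']$, so Lemma \ref{lem:modes} gives $\psi\equiv0$. This contradicts $\sup_{B_1}f_n=1$, and \eqref{rate} is proved.

Finally, suppose that a solution satisfies $|\V-\W|=o(|x|^{(d-1)/2})$. The nodal set of $\W_\infty$ disconnects $\R^N$, so by \eqref{size} and homogeneity it contains a point $\theta\in\S\setminus Z(\W_\infty)$. By Lemma \ref{lem:stab}, near $\theta$ we have $\W^r=[h_r]_{ab}$, with $h_r\to h$ smoothly and $\nabla h(\theta)\ne0$. Choose zeros $\theta_r\to\theta$ of $h_r$, and put $\lambda:=r^{(d-1)/2}$. The maps $x\mapsto\lambda^{-1}\V(r\theta_r+x/\lambda)$ solve \eqref{system}, and converge locally uniformly to $[\nabla h(\theta)\cdot x]_{ab}$. By elliptic estimates the limit should be of class $C^1$, which it is not.
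\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Sufficiency follows from Theorem \ref{thm:main}. Conversely, let $\W$ be a blow-down limit. In view of the results of \cite{ST} recalled in Section \ref{sec:prel}, and since each $W_a$ is a limit of subharmonic functions, we only have to show that $\hat W_a$ is superharmonic. The blow-down sequence solves \eqref{eps} with $\eps\to0$. It is locally separated by Lemma \ref{lem:sep}($i$), and $u-v\to\hat W_a$ locally uniformly. By Lemma \ref{lem:comp}($ii$) with $m=\rho$ fixed, $\hat W_a-h$ satisfies the minimum principle on small balls for every smooth subharmonic $h$. Hence $\hat W_a$ is superharmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The first assertion is a case of Theorem \ref{thm:main}. For the converse, let $\V$ have growth rate $d$, which is a positive integer. Let $\mathcal P$ be the space of harmonic polynomials of degree at most $d$, and write $[P]:=(P^+,P^-)$. Note that $|[P]-[Q]|=|P-Q|$. Set
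\[
F(r):=\min_{P\in\mathcal P}\sup_{B_r}|\V-[P]|=o(r^{d+1/2}).
\]
Fix $\gamma\in((d-1)/2,d/2)$, which is not an integer. We claim that $F(r)=O(r^\gamma)$.

If not, let $r_n$ maximize $F(r)/(r^\gamma+r^{d+1/2}/n)$ over $[1,+\infty)$. As above, $r_n\to+\infty$, $F(r_n)\ge r_n^\gamma$, and $F(tr_n)\le t^{d+1/2}F(r_n)$ for $t\ge1$. Let $P_n$ be optimal for $F(r_n)$. Comparing the optimal polynomials at consecutive radii $2^jr_n$, we get
\[
\sup_{B_{tr_n}}|\V-[P_n]|\le Ct^{d+1/2}F(r_n)\qquad\text{for }t\ge1.
\]
Put $M_n:=H(r_n)^{1/2}=r_n^{d+o(1)}$ and
\[
\U_n:=\V(r_n\,\cdot)/M_n,\qquad Q_n:=P_n(r_n\,\cdot)/M_n,\qquad\delta_n:=F(r_n)/M_n.
\]
Along a subsequence, $\U_n\to[\Psi]$ with $0\ne\Psi\in\mathcal P$. Hence $\delta_n\to0$ and $Q_n\to\Psi$. Since $\eps_n=r_n^{-(d+1)/2+o(1)}$, we have $\delta_n\ge\eps_n^{1-2\eta}$ for some $\eta>0$.

Proposition \ref{prop:lin} with $\W_n=[Q_n]$ gives a harmonic section $\psi$. The function $\sign(\Psi)\psi$ extends harmonically off a polar set, is locally bounded, and is $O(|x|^{d+1/2})$. It is therefore a polynomial $Q\in\mathcal P$. Apply the proposition again with $\W_n=[Q_n+\delta_nQ]$. This time the limit section vanishes, so
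\[
\sup_{B_1}|\U_n-[Q_n+\delta_nQ]|=o(\delta_n).
\]
This contradicts the definition of $F(r_n)$, and proves the claim.

Now let $P^{(j)}$ be optimal for $F(2^j)$. The part of degree $l$ of $P^{(j+1)}-P^{(j)}$ has coefficients $O(2^{j(\gamma-l)})$. So the parts of degree $l>\gamma$ of $P^{(j)}$ converge; let $P$ be the sum of their limits. Summing the geometric series gives $\sup_{B_{2^j}}|P^{(j)}-P|\le C2^{j\gamma}$, whence $|\V-[P]|\le C(1+|x|)^\gamma$. The polynomial $P$ does not depend on $\gamma\in((d-1)/2,d/2)$, since this interval contains no integer. It has degree $d$, because $\V$ has growth rate $d>\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} O. Alper, \emph{On the singular set of free interface in an optimal partition problem}, Comm. Pure Appl. Math. 73 (2020); theorem numbers as in arXiv:1805.03191.

\bibitem{BLWZ} H. Berestycki, T.-C. Lin, J. Wei, C. Zhao, \emph{On phase-separation models: asymptotics and qualitative properties}, Arch. Ration. Mech. Anal. 208 (2013).

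\bibitem{BTWW} H. Berestycki, S. Terracini, K. Wang, J. Wei, \emph{On entire solutions of an elliptic system modeling phase separations}, Adv. Math. 243 (2013).

\bibitem{BCCM} G. Berkolaiko, Y. Canzani, G. Cox, J. L. Marzuola, \emph{Homology of spectral minimal partitions}, arXiv:2406.04225.

\bibitem{Ca} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. Part I}, Rev. Mat. Iberoam. 3 (1987).

\bibitem{CHS} L. Caffarelli, R. Hardt, L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984).

\bibitem{CKL} L. Caffarelli, A. Karakhanyan, F.-H. Lin, \emph{The geometry of solutions to a segregation problem for nondivergence systems}, J. Fixed Point Theory Appl. 5 (2009).

\bibitem{CL} L. Caffarelli, F.-H. Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. 21 (2008).

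\bibitem{CS} J.-B. Casteras, C. Sourdis, \emph{Construction of a solution for the two-component radial Gross--Pitaevskii system with a large coupling parameter}, J. Funct. Anal. 279 (2020).

\bibitem{CTV} M. Conti, S. Terracini, G. Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005).

\bibitem{DWZ} E. N. Dancer, K. Wang, Z. Zhang, \emph{The limit equation for the Gross--Pitaevskii equations and S. Terracini's conjecture}, J. Funct. Anal. 262 (2012).

\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{GS} M. Gromov, R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{HHL} Q. Han, R. Hardt, F.-H. Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. 51 (1998).

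\bibitem{HHT} B. Helffer, T. Hoffmann-Ostenhof, S. Terracini, \emph{Nodal domains and spectral minimal partitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{KPV} M. Kowalczyk, A. Pistoia, G. Vaira, \emph{Phase separating solutions for two component systems in general planar domains}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{OV} R. Ognibene, B. Velichkov, \emph{Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems}, arXiv:2412.00781.

\bibitem{ST} N. Soave, S. Terracini, \emph{Liouville theorems and $1$-dimensional symmetry for solutions of an elliptic system modelling phase separation}, Adv. Math. 279 (2015).

\bibitem{SZ14} N. Soave, A. Zilio, \emph{Entire solutions with exponential growth for an elliptic system modelling phase separation}, Nonlinearity 27 (2014).

\bibitem{SZ15} N. Soave, A. Zilio, \emph{Uniform bounds for strongly competing systems: the optimal Lipschitz case}, Arch. Ration. Mech. Anal. 218 (2015).

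\bibitem{SZ16} N. Soave, A. Zilio, \emph{Multidimensional entire solutions for an elliptic system modelling phase separation}, Anal. PDE 9 (2016).

\bibitem{SZ17} N. Soave, A. Zilio, \emph{On phase separation in systems of coupled elliptic equations: asymptotic analysis and geometric aspects}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{TT} H. Tavares, S. Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations 45 (2012).

\bibitem{Wa1} K. Wang, \emph{On the De Giorgi type conjecture for an elliptic system modeling phase separation}, Comm. Partial Differential Equations 39 (2014).

\bibitem{Wa2} K. Wang, \emph{Harmonic approximation and improvement of flatness in a singular perturbation problem}, Manuscripta Math. 146 (2015).

\bibitem{WZ} K. Wang, Z. Zhang, \emph{Some new results in competing systems with many species}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

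\end{thebibliography}

\end{document}
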